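\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cf}{\mathbf{1}}

\title[The Aldous diffusion as a strong solution]{The Aldous diffusion as the strong solution\\ of an equation driven by white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Aldous diffusion, the evolution of the Brownian continuum random tree that arises as the scaling limit of the Aldous chain, is governed by an explicit stochastic equation driven by one space-time white noise. We order the two subtrees at each branch point by age and record the tree as a family of nested subintervals of $(0,1)$. Each endpoint then follows a Jacobi flow, with a drift given by its nesting depth. The equation does not prescribe where new branch points appear. We prove that it nevertheless has a pathwise unique strong solution from every initial state, and that all solutions driven by the same noise agree after an explicit time of mean $(1+2\log 2)/3$. In stationarity the noise can in turn be recovered from the unordered trees. Thus the Aldous diffusion and its driving noise generate the same filtration.
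\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\bT_n$ be the set of rooted binary trees with leaves labeled by $[n]=\{1,\ldots,n\}$. We include an edge between the root and the first branch point, so that there are $2n-1$ edges. The \emph{Aldous chain} \cite{Aldous00} moves on $\bT_n$ by detaching a leaf and grafting it onto one of the $2n-3$ remaining edges. We let each of these $n(2n-3)$ moves occur at rate one. The chain is reversible under the uniform law, whose scaling limit is the Brownian continuum random tree (CRT) \cite{AldousCRT3}. Aldous \cite{AldousProblem} conjectured that the chain converges to a diffusion on continuum trees. His evidence was local: the masses of the components around finitely many branch points approach a Wright--Fisher diffusion with some negative mutation rates, until one of these branch points disappears. See Pal \cite{Pal13}.

The difficulty is to say how lost branch points are replaced. Forman, Pal, Rizzolo and Winkel \cite{FPRW18} did this for one branch point, by combining the interval partition evolutions of \cite{FPRW20} with a resampling step. In \cite{FPRW23} they took a projective limit of such processes and obtained the \emph{Aldous diffusion}, a stationary, path-continuous Markov process in the Gromov--Hausdorff--Prokhorov (GHP) space. L\"ohr, Mytnik and Winter \cite{LMW} characterized an unrooted version without distances by a martingale problem. These constructions determine the law of the process. They do not give a stochastic equation that produces it from a prescribed noise, as the reflected stochastic heat equation does for local moves on Dyck paths \cite{EL,Zambotti}. Nor is it clear that the fluctuations of mass are the only randomness involved, since each move of the chain also chooses a place for a new branch point.

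In this paper we give such an equation and prove that it is well posed. The fluctuations of mass turn out to determine everything else, including the births of branch points and, in stationarity, the metric.

\begin{definition}\label{def:nest}
A \emph{nest} is a set $N$ of nonempty open subintervals of $(0,1)$, including the \emph{root} $(0,1)$, such that any two members are disjoint or nested, no two have the same left endpoint, and for each $\varepsilon>0$ only finitely many are longer than $\varepsilon$.

The \emph{depth} $k(I)$ of $I\in N$ is the number of members that strictly contain $I$. The smallest of these is the \emph{parent} of $I$, and $I$ is its \emph{child}. The \emph{gasket} $\Gamma(J)$ of $J\in N$ is the closure of $J$ minus the union of its children. The nest is \emph{full} if all gaskets are Lebesgue null.
\end{definition}

A nest encodes an ordered binary tree of unit mass. Let $I=(a,b)$ be a member other than the root, and let $c$ be the left endpoint of its parent. We call $I$ a \emph{branch point}, with \emph{left side} $(c,a)$ and \emph{right side} $(a,b)$. The sides represent its two subtrees and have masses
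\[
\ell(I)=a-c,\qquad r(I)=b-a .
\]
The children of $J$ thus form the spinal interval partition along the leftmost path in $J$. Fullness says that no mass lies on these paths.

Independent uniform points $U_1,\ldots,U_m$ in $(0,1)$ a.s.\ span a tree in $\bT_m$, the \emph{sample shape}. The leaf sets of its subtrees are the singletons and the nonempty sets $\{i\colon U_i\in(c,x]\}$ with $J=(c,d)\in N$ and $x\in\Gamma(J)$. Equivalently, among three sample points $x<y<z$, the point $y$ is paired with $z$ if some member of $N$ contains $y$ and $z$ but not $x$, and is paired with $x$ otherwise. Let $\Phi^\tau(N)$ be the probability that the sample shape is $\tau\in\bT_m$. We give the vector $\Phi(N)=(\Phi^\tau(N))_\tau$ the product topology. For continuum trees we define $\Phi$ by sampling from the mass measure, and for $T\in\bT_n$ by sampling leaves without replacement, with $\Phi^\tau(T)=0$ if $m>n$.

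Let $W$ be a white noise on $[0,\infty)\times[0,1]$ with respect to a filtration $(\cF_t)$ satisfying the usual conditions. Our driving noise is its centered version
\[
B(dt,x)=\int_0^1\big(\cf\{u\le x\}-x\big)\,W(dt,du),\qquad x\in[0,1].
\]

\begin{definition}\label{def:solution}
A \emph{trajectory} is a continuously varying nonempty interval $I_t=(a_t,b_t)$, defined on a \emph{lifetime} $[0,\zeta)$ or $(\beta,\zeta)$. A \emph{nest evolution} is a countable family of trajectories, including the constant root, with the following properties.
\begin{enumerate}[label=(E\arabic*),ref=(E\arabic*)]
\item\label{E1} The intervals alive at time $t$ are distinct and form a nest $N_t$, which is full for a.e.\ $t$.
\item\label{E2} For all $\varepsilon,T>0$, only finitely many trajectories exceed length $\varepsilon$ during $[0,T]$.
\item\label{E3} If the lifetime is $(\beta,\zeta)$, then $r(I_t)\to0$ as $t\downarrow\beta$. If $\zeta<\infty$, then $\ell(I_t)\wedge r(I_t)\to0$ as $t\uparrow\zeta$.
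\end{enumerate}
A \emph{solution} is an $(\cF_t)$-adapted nest evolution in which, for each $s\ge0$, every trajectory alive at time $s$ satisfies on $[s,\zeta)$ the equations
\begin{equation}\label{eq:main}
\begin{split}
da_t&=2B(dt,a_t)+\big(a_t-k(I_t)\big)\,dt,\\
db_t&=2B(dt,b_t)+\big(b_t-k(I_t)-1\big)\,dt,
\end{split}
\end{equation}
where $k(I_t)$ is the depth of $I_t$ in $N_t$.
\end{definition}

Equation \eqref{eq:main} only moves the branch points that exist. New ones are forced to appear by fullness, much as the reflection term in Skorokhod's equation is forced by a constraint.

\begin{theorem}\label{thm:strong}
For every $\cF_0$-measurable random nest $N_0$ there is a solution starting from $N_0$. It is adapted to the augmented filtration generated by $N_0$ and $B$. Any two solutions starting from $N_0$ are indistinguishable.
\end{theorem}

\begin{theorem}\label{thm:sync}
Let $dZ_t=2B(dt,Z_t)+(Z_t-2)\,dt$ with $Z_0=1$, and let $S$ be the time at which $Z$ hits zero. Then $\bE S=(1+2\log2)/3$, and $S$ has an exponential tail. There is a process $N^\circ$, adapted to the filtration of $B$, such that every solution, whatever its initial state, a.s.\ satisfies $N_t=N^\circ_t$ for all $t\ge S$.
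\end{theorem}

\begin{theorem}\label{thm:chain}
Let $N$ be a solution and let $(T^n_t,\,t\ge0)$ be Aldous chains on $\bT_n$. If $\Phi(T^n_0)\to\Phi(N_0)$ in distribution, then $(\Phi(T^n_t),\,t\ge0)\to(\Phi(N_t),\,t\ge0)$ in finite-dimensional distributions.
\end{theorem}

Every deterministic sequence of initial trees has a subsequence to which Theorem \ref{thm:chain} applies; see the end of Section \ref{sec:shapes}. For our main result, let the noise be defined at all real times. A \emph{two-sided solution} is a process whose restriction to each half-line $[s,\infty)$ is a solution.

\begin{theorem}\label{thm:main}
There is a unique two-sided solution $N^*$. There is a GHP-continuous process $(\cT_t,\,t\in\bR)$ with the law of the Aldous diffusion such that $\Phi(\cT_t)=\Phi(N_t^*)$ a.s.\ for each $t$. Up to null sets, for every $t\in\bR$,
\begin{equation}\label{eq:filtrations}
\sigma(\cT_s,\,s\le t)=\sigma(N^*_s,\,s\le t)=\sigma\big(\text{increments of $B$ before time $t$}\big).
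\end{equation}
The map from $B$ to $\cT$ commutes with time shifts. For $s<t$, the tree $\cT_t$ agrees with a function of the increments of $B$ on $[s,t]$ outside an event of probability $\bP(S>t-s)$.
\end{theorem}

The Aldous diffusion is therefore a causal and causally invertible function of a white noise. In particular, it is a Bernoulli flow, its square-integrable functionals have Wiener chaos expansions, and the martingales of its filtration are stochastic integrals against $B$. We use \cite{FPRW23} only to identify $\cT$ and to obtain its GHP-continuity.

\subsection{From the Aldous chain to nesting depths}

Here is an informal derivation of \eqref{eq:main}. Draw the tree in the plane and always graft the moving leaf to the right of the chosen edge. At each branch point, the right subtree is then the younger one. Consider the gap between the two subtrees of a branch point of depth $k$, and suppose that $i$ leaves lie to its left. They form $k$ complete subtrees, with $2i-k$ edges in all. As long as none of these subtrees vanishes, $i$ increases at rate $(n-i)(2i-k)$ and decreases at rate $i(2n-2i+k-1)$. So $a=i/n$ has drift $a-k$ and limiting variance $4a(1-a)$ per unit time. Two gaps feel the same moves to their common left, and this gives the covariance of $B$.

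When the left subtree of a branch point vanishes, the right subtree takes its place, and all depths inside it drop by one. This event plays the role of the clock change in \cite{FPRW18}. It makes each level of the nest depend on the deeper levels, so that \eqref{eq:main} cannot be solved one depth at a time.

\subsection{Flows, spindles, and light cones}

For constant $k$, the equations in \eqref{eq:main} describe Jacobi flows, studied by Bertoin and Le Gall \cite{BLG}, Dawson and Li \cite{DL}, and A\"id\'ekon, Hu and Shi \cite{AHS}. The closest earlier work is that of A\"id\'ekon, Shi and Wang \cite{ASW}. They cut a half-plane into spindles using two squared Bessel flows driven by one white noise, and they recover the interval partition evolutions of \cite{FPRW20} as slices. In terms of trees, this describes a single spine. Our Proposition \ref{prop:cone} is a counterpart of their construction for domains with random boundaries. We obtain it from the set of points that can be reached by switching between two drifts, an idea borrowed from the light cones of Miller and Sheffield \cite{MS}.

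We repeat this construction in every gap of the light cone, and we keep following a gap after its branch point has disappeared. The main issue is whether the gaps shrink to points, since any interval left over could hold randomness that the noise does not see. Proposition \ref{prop:mesh} shows that they do. The estimate is borderline and needs the logarithmic cutoff of Yamada and Watanabe \cite{YW}. For uniqueness we compare sums of squared masses. F\'eray and Teyssier \cite{FT} used the drift of such a sum in the coupling by which they proved that the Aldous chain mixes in order $n^2$ steps.

\section{Flow lines: preliminaries}\label{sec:prel}

\noindent Set $B(dt,x)=0$ for $x\notin[0,1]$. A \emph{line of index $p$}, where $p$ is a locally bounded progressive process, is a continuous adapted solution of
\[
dX_t=2B(dt,X_t)+(X_t-p_t)\,dt .
\]
Lines may start at a positive time and may be stopped at a stopping time. The constants $0$ and $1$ are lines of indices $0$ and $1$.

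\begin{lemma}\label{lem:lines}
Let $X$ and $Y$ be lines of indices $p$ and $q$.
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item\label{l:max} $X\vee Y$ is a line of index $p\cf\{X>Y\}+q\cf\{X\le Y\}$, and similarly for $X\wedge Y$.
\item\label{l:comp} If $p\ge q$ between two stopping times, then $e^{-t}(X_t-Y_t)^+$ is a nonnegative local supermartingale there. In particular, once $X\le Y$, this inequality persists.
\item\label{l:exist} For an integer-valued index with finitely many jumps there is a pathwise unique line from any starting point, and it is a strong solution.
\item\label{l:equi} Fix a countable family of lines with indices in $[0,K]$. Almost surely, for all $\varepsilon,T>0$ there is $h>0$ such that every line $X$ of the family satisfies $|X_t-X_s|\le\varepsilon$ whenever $X_s\in[0,1]$ and $s\le t\le(s+h)\wedge T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d\langle X-Y\rangle\le4|X-Y|\,dt$, the local time of $X-Y$ at zero vanishes \cite[Lemma IX.3.3]{RY}. Tanaka's formula gives $d(X-Y)^+=\cf\{X>Y\}\,d(X-Y)$, which proves (i), (ii) and pathwise uniqueness. For a constant index, the coefficients are continuous and of linear growth, so the Yamada--Watanabe theorem gives a strong solution, as in \cite[Section 2]{DL}. Restarting at the jumps of the index proves (iii).

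For (iv), let $\varepsilon<\frac12$, and start lines of indices $0$ and $K$ from all points $(jh,i\varepsilon)\in[0,T]\times[-1,2]$. By fourth moments, the probability that one of them moves by more than $\varepsilon$ within time $2h$ is $O(h)$. So a.s.\ there is a dyadic $h$ for which none does. Comparison with these lines by (ii) gives $|X_t-X_s|\le3\varepsilon$.
\end{proof}

If $0\le X\le Y\le1$ are lines of indices $p$ and $q$, we say that the interval $(X,Y)$ has \emph{dimension} $p-q$. We extend this additively to finite disjoint unions and proper differences. The Lebesgue measure $w$ of a set $A$ of dimension $\delta$ satisfies
\[
dw=2\int_0^1(\cf_A(u)-w)\,W(dt,du)+(w+\delta)\,dt .
\]
For disjoint sets of dimensions $\delta_i$, the drift in It\^o's formula is therefore given by the Wright--Fisher operator
\begin{equation}\label{eq:WF}
\cG=2\sum_iw_i\partial_i^2-2\sum_{i,j}w_iw_j\partial_i\partial_j+\sum_i(w_i+\delta_i)\partial_i .
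\end{equation}
For a single set this is $L_\delta f(x)=2x(1-x)f''(x)+(x+\delta)f'(x)$.

For $\eta\in(0,1)$ we fix a smooth nondecreasing $\varphi_\eta\colon[0,1]\to[0,1]$ that vanishes near $0$, equals $1$ on $[\eta,1]$, and satisfies $x\varphi_\eta'(x)\le\eta$. This is possible because $\int_{0+}dx/x=\infty$. The function $f_\eta(x)=\int_0^x2y\varphi_\eta(y)\,dy$ is convex, lies between $x^2-\eta^2$ and $x^2$, and satisfies
\begin{equation}\label{eq:feta}
L_{-2}f_\eta=-2x^2\varphi_\eta+4x^2(1-x)\varphi_\eta',\qquad
L_{-1}f_\eta=(1-x)\big(2x\varphi_\eta+4x^2\varphi_\eta'\big).
\end{equation}

Birth times need not be stopping times. We therefore apply stochastic calculus to an adapted family of paths only from dyadic times $s$ onwards, after enumerating the paths alive at $s$ in an $\cF_s$-measurable way. The next lemma adds up the results.

\begin{lemma}\label{lem:sum}
Consider an adapted countable family of continuous real paths $Y^i$ with lifetimes $[0,\zeta_i)$ or $(\beta_i,\zeta_i)$. Suppose that from each dyadic time in its life, $dY^i=\mu^i\,dt+\int\nu^i(u)W(dt,du)$ with bounded integrands. Suppose also that on each bounded time interval only finitely many triples $(Y^i,\mu^i,\nu^i)$ are not identically zero, and that each triple with lifetime $(\beta_i,\zeta_i)$ vanishes near $\beta_i$. Then, summing over living paths,
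\[
\sum_iY^i_t=\sum_iY^i_0+\int_0^t\sum_i\mu^i_s\,ds+\int_0^t\!\!\int_0^1\sum_i\nu^i_s(u)\,W(ds,du)-\sum_{i\colon\zeta_i\le t}Y^i_{\zeta_i-}.
\]
\end{lemma}

\begin{proof}
Take $h$ dyadic. On each interval $[jh,(j+1)h]$, add the equations of the first $K$ paths alive at time $jh$. With probability tending to one as $K\to\infty$ and then $h\to0$, every omitted triple vanishes on the grid interval in question, for all $jh\le t$. On this event the truncated sums are the full sums, and the claim follows from the local property of stochastic integrals.
\end{proof}

In all our applications $\sum_i\nu^i$ is bounded, so the stochastic integral is a martingale.

\begin{lemma}\label{lem:persist}
In a solution, the depth $k$ of a branch point is nonincreasing and right-continuous, and the left endpoint of its parent is a line of index $k-1$. Both of its sides have dimension $-1$. Whether one branch point lies in a given side of another does not change while both live.
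\end{lemma}

\begin{proof}
For two trajectories, the alternatives $I\subset I'$, $I'\subset I$ and $I\cap I'=\emptyset$ are exclusive and closed in time, so one of them holds throughout their common life. A newborn interval is too short to contain an older one. Hence the finite set of members containing $I$ can only lose elements. When one is lost, its length does not vanish, so its left mass does, by \ref{E3}. The left endpoint of the parent of $I$ is thus continuous when the parent changes, and \eqref{eq:main} gives its index. Finally, any other member lies in the left side of $I$, is disjoint from that side, or contains $I$. These alternatives are again exclusive and closed.
\end{proof}

\section{Nest evolutions}

\noindent This section contains the proofs of Theorems \ref{thm:strong} and \ref{thm:sync}. We first build a solution from the noise and then compare it with an arbitrary one.

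\subsection{Regions and light cones}

A \emph{region} is an adapted trajectory $R_t=(c_t,d_t)\subset(0,1)$ whose length tends to zero at each finite open end of its lifetime, with two further pieces of data. The first is a nonincreasing right-continuous integer process $\kappa_t\ge0$. The second is a right-continuous status, \emph{active} or \emph{dissolved}, which can change only from active to dissolved. We call lines of index $\kappa+1$ \emph{slow} and lines of index $\kappa+2$ \emph{fast}. We require that $c$ is a line of index $\kappa$, and that $d$ is slow while $R$ is active and fast afterwards. So active regions have dimension $-1$ and dissolved regions have dimension $-2$. A \emph{generation} is a countable adapted family of regions that are disjoint at each time, satisfy \ref{E2}, and have $\kappa$ bounded by a common constant.

A region alive at time $0$ will be given an $\cF_0$-measurable closed initial set $G_0\subset[c_0,d_0]$ containing $c_0$ and $d_0$. A \emph{path} of $R$ is a line that is always slow or fast and that switches only at finitely many prescribed dyadic times. It starts either from $d_s$ at a dyadic time $s$ in the life of $R$, or at time $0$ from a fixed countable dense subset of $G_0$. There are countably many paths. The \emph{light cone} of $R$ is
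\[
G_t=\{c_t,d_t\}\cup\Big(\overline{\{X_t\colon X\text{ is a path started by time }t\}}\cap[c_t,d_t]\Big).
\]
Its \emph{gaps} are the components of $R_t\setminus G_t$. By Lemma \ref{lem:lines}\ref{l:comp}, a path that reaches $c$ stays at or below $c$. A path can exceed $d$ only when $R$ is dissolved, and it then stays at or above $d$. No path exceeds $1$.

\begin{proposition}\label{prop:cone}
Almost surely, the gaps of the light cones of a generation form another generation. Here a gap $(c',d')$ in the region $(c,d)$ is active with $\kappa'=\kappa+1$ while $c'>c$, and dissolved with $\kappa'=\kappa$ otherwise. Each light cone $G_t$ is Lebesgue null for a.e.\ $t$.
\end{proposition}

\begin{proof}
\emph{Step 1: continuity.} The set $G_t$ is the closure of the set formed by $c_t$, $d_t$ and the clipped positions $(X_t\vee c_t)\wedge d_t$ of the paths. These functions are locally equicontinuous by Lemma \ref{lem:lines}\ref{l:equi}, and new paths start on $d$. Hence $t\mapsto G_t$ is continuous for the Hausdorff distance.

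\emph{Step 2: transport of gaps.} Let $(a,b)$ be a gap at a dyadic time $s$. Let $A$ be the slow line from $a$ and $D$ the fast line from $b$. Put $c'=A\vee c$ and $d'=D$ until they meet. Since $D\le d$, they meet no later than the death of $R$. We claim that $(c'_t,d'_t)$ is a gap of $G_t$.

Paths at or below $a$ at time $s$ stay at or below $A$. Paths at or above $b$, and paths started later from $d$, stay at or above $D$. So $G_t$ misses $(c'_t,d'_t)$. If $a=c_s$, then $c'=c$. Otherwise $a$ is a limit of positions of paths at time $s$. Continue these as slow lines. By Lemma \ref{lem:lines}\ref{l:comp}, their positions at time $t$ converge to $A_t$ in probability. Thus $c'_t\in G_t$ a.s.\ for each $t$, and then for all $t$ by Step 1. The same argument applies to $d'$, which proves the claim. Lemma \ref{lem:lines} also shows that $c'$ and $d'$ have the required indices, that $c'=c$ persists once it holds, and that distinct gaps stay disjoint.

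\emph{Step 3: trajectories.} Apply Lemma \ref{lem:lines}\ref{l:equi} to the countably many lines of Step 2. Let $(a,b)$ be a gap at any time $t>0$. For dyadic $s<t$ close to $t$, Step 1 gives a gap of $G_s$ that contains the middle half of $(a,b)$. At time $t$, its transport contains the midpoint of $(a,b)$, and so equals $(a,b)$. Transports from different times are consistent, by pathwise uniqueness. Hence each gap lies on a unique maximal trajectory.

Suppose that the length of such a trajectory does not tend to zero at the left end $\beta$ of its lifetime. Then $R$ is alive at $\beta$, and by equicontinuity and Step 1 the trajectory converges to a gap of $G_\beta$. By the previous paragraph and maximality, $\beta=0$ and the lifetime includes $0$. To check \ref{E2}, take $h$ small. Any trajectory that exceeds length $\varepsilon$ during $[0,T]$ is then longer than $\varepsilon/2$ at the next multiple of $h$, and at most $2/\varepsilon$ gaps in the whole generation can be that long at one time.

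\emph{Step 4: the light cone is null.} Fix a dyadic time $s$ in the life of $R$. Extend the paths that start after $s$ back to time $s$ along $d$. Take the first $j$ paths in an enumeration, clip them to $[c,d]$, and arrange them in order as
\[
c=Y_0\le Y_1\le\cdots\le Y_{j+1}=d .
\]
By Lemma \ref{lem:lines}\ref{l:max}, the $Y_i$ are lines with indices in $[\kappa,\kappa+2]$, and $Y_i$ is slow or fast whenever $Y_i>c$. So among the positive spacings $x_i=Y_{i+1}-Y_i$, the leftmost has dimension at least $-2$ and all others have dimension at least $-1$.

For $\varepsilon\le\frac12$, let $f(0)=0$ and $f'(x)=x(x+\varepsilon)^{-1/2}$. Then $0\le f'\le1$, $f'(0)=0$, and
\[
L_{-1}f(x)=(1-x)\,\varepsilon x\,(x+\varepsilon)^{-3/2}\ge\frac{x\cf\{x\le\varepsilon\}}{6\sqrt\varepsilon}.
\]
Since $0\le\sum_if(x_i)\le1$, It\^o's formula yields
\[
\bE\int_s^{T\wedge\zeta}\sum_ix_i(t)\cf\{x_i(t)\le\varepsilon\}\,dt\le6(1+T)\sqrt\varepsilon .
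\]
All but countably many points of $G_t$ lie in a spacing of length at most $\varepsilon$ for all large $j$. By Fatou's lemma, $\bE\int_s^{T\wedge\zeta}\mathrm{Leb}(G_t)\,dt$ obeys the same bound. Now let $\varepsilon\to0$.
\end{proof}

\subsection{Construction of a solution}\label{sec:construction}

Let $\cR_0$ consist of the region $(0,1)$, always active, with $\kappa=0$. Let $\cR_{n+1}$ be the generation of gaps of the light cones of $\cR_n$. We use two choices of initial sets.

In the \emph{construction from $N_0$}, the regions of $\cR_n$ alive at time $0$ are, inductively, the members $J\in N_0$ of depth $n$. We give $J$ the initial set $\Gamma(J)$.

In the \emph{blank construction}, the root has initial set $\{0,1\}$. Its only initial gap is the dissolved region $(0,Z_t)$, $t<S$, of Theorem \ref{thm:sync}. We discard this region from $\cR_1$. No region other than the root is then alive at time $0$.

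In both cases, the value of $\kappa$ for $R\in\cR_n$ is the number of active regions in $\cR_1,\ldots,\cR_n$ that contain $R$.

\begin{proposition}\label{prop:mesh}
In both constructions, a.s.\ for all $T$,
\[
\sup_{t\le T}\,\max_{R\in\cR_n}|R_t|\longrightarrow0\qquad\text{as }n\to\infty .
\]
\end{proposition}

\begin{proof}
We first show that for each $\varepsilon>0$,
\begin{equation}\label{eq:active}
A_n(\varepsilon):=\bE\int_0^T\sum_{R\in\cR_n}|R_t|\,\cf\{R_t\text{ is active},\ |R_t|\ge\varepsilon\}\,dt\longrightarrow0 .
\end{equation}
Take a smooth $g\ge0$ that vanishes on $[0,\varepsilon/2]$ and equals $1$ on $[\varepsilon,1]$. For a region with left endpoint $c$, length $x$ and dimension $\delta$, the product $c\,g(x)$ has drift
\[
-\kappa g(x)+c\,g(x)+c\,L_\delta g(x)-4cx\,g'(x).
\]
At most $2/\varepsilon$ regions of $\cR_n$ contribute at any time. Lemma \ref{lem:sum} therefore gives
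\[
\bE\int_0^T\sum_{R\in\cR_n}\kappa_t(R)\,g(|R_t|)\,dt\le C_{\varepsilon,T}\qquad\text{for all }n.
\]
For $u\in(0,1)$, let $K_n(t,u)$ be the value of $\kappa$ for the region of $\cR_n$ that contains $u$ at time $t$, if there is one and its length is at least $\varepsilon$. Let $K_n(t,u)=0$ otherwise. The integral of $K_n$ under $\bP\otimes dt\otimes du$ is at most $C_{\varepsilon,T}$. If $u$ lies in active regions of length at least $\varepsilon$ in infinitely many generations, then $K_n(t,u)\to\infty$. By Fatou's lemma this happens only on a null set, and bounded convergence gives \eqref{eq:active}.

Now fix $0<\eta<\rho$, and choose $\varepsilon$ so that $\varphi_\eta=0$ on $[0,\varepsilon]$. By \eqref{eq:feta},
\[
L_{-2}f_\eta(x)\le4\eta x,\qquad L_{-1}f_\eta(x)\le4\eta x+2x\cf\{x\ge\varepsilon\}.
\]
Let $H_n$ be the first time at which a region of $\cR_n$ has length at least $\rho$. Apply Lemma \ref{lem:sum} to $\sum_{R\in\cR_n}f_\eta(|R_t|)$ and stop at $H_n\wedge T$. Since the lengths sum to at most one,
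\[
(\rho^2-\eta^2)\,\bP(H_n\le T)\le\bE\sum_{R\in\cR_n}f_\eta(|R_0|)+4\eta T+2A_n(\varepsilon).
\]
The first term on the right tends to zero, because a nest has only finitely many members longer than $\varepsilon$. Letting $n\to\infty$ and then $\eta\to0$ gives $\bP(H_n\le T)\to0$. The supremum in the statement decreases with $n$, so it tends to zero a.s.
\end{proof}

Let $N_t$ be the set of regions, of all generations, that are active at time $t$ in the construction from $N_0$. Define $N_t^\circ$ in the same way from the blank construction.

\begin{proposition}\label{prop:exist}
The process $N$ is a solution starting from $N_0$, adapted to $N_0$ and $B$. Almost surely, for a.e.\ $(t,u)$, the point $u$ lies in a member of $N_t$ of each depth. The latter also holds for $N^\circ$ on $\{t>S\}$.
\end{proposition}

\begin{proof}
Any two regions are disjoint or nested. A region is active exactly when its left endpoint is strictly larger than that of the enclosing region of the previous generation. Hence active regions have distinct left endpoints, and their depths in $N_t$ equal their values of $\kappa$. This gives \eqref{eq:main}. Also, the parent of an active region in $N_t$ has the same left endpoint as the enclosing region of the previous generation. A region therefore ceases to be active exactly when one of its two sides vanishes, which gives \ref{E3}. Each generation satisfies \ref{E2}, and by Proposition \ref{prop:mesh} only finitely many generations exceed length $\varepsilon$ during $[0,T]$. So $N$ satisfies \ref{E2}, and each $N_t$ is a nest.

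By Proposition \ref{prop:cone}, for a.e.\ $(t,u)$ the point $u$ lies in a region of every generation, provided that $t>S$ in the blank construction. These open intervals shrink to $u$, so their left endpoints increase strictly infinitely often. Thus $u$ lies in infinitely many active regions, and hence in one of each depth. In particular $N_t$ is full for a.e.\ $t$. All lines used are strong solutions, which gives adaptedness.
\end{proof}

\subsection{Pathwise uniqueness and synchronization}

\begin{proposition}\label{prop:contain}
Let $N'$ be any solution. In the construction from $N_0'$, and also in the blank construction, a.s.\ the active part of every region, if nonempty, is a trajectory of $N'$, and its depth in $N'$ is $\kappa$.
\end{proposition}

\begin{proof}
Children and gaskets refer to $N'$ in this proof. We prove the claim by induction on the generation $n$, together with the following statement.
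\begin{quote}
$(*)$ For each $R=(c,d)\in\cR_n$ and each $t$ in its life, there is $J_t\in N'_t$ with left endpoint $c_t$ and depth $\kappa_t$ such that $d_t\in\Gamma(J_t)$. If $R_t$ is active, then $J_t=R_t$.
\end{quote}
Both are clear for $n=0$. Assume them for $n$, and fix $R\in\cR_n$. The interval $J_t$ contains $R_t$ and has a continuous left endpoint. By \ref{E2}, \ref{E3} and the distinctness of left endpoints, it follows one trajectory until that trajectory dies, and then passes to the smallest surviving member that contained it. These changes occur at isolated times. In particular, a child of $J_t$ remains a child as long as it and $R$ are alive. Its left endpoint is slow and its right endpoint is fast.

\smallskip
\emph{Step 1: the light cone of $R$ is contained in $\Gamma(J_t)$.}
Let $s$ be dyadic, and let $X$ be a slow line or a fast line started at time $s$ from an $\cF_s$-measurable point of $\Gamma(J_s)\cap[c_s,d_s]$. We show that a.s.\ $X_t\in\Gamma(J_t)$ whenever $X_t\in R_t$. Paths start in the gasket, so induction on their switching times then completes the step.

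Call a trajectory $I=(a,b)$ of $N'$ a \emph{trap} if it is born at a time $\beta\ge s$ and, throughout some interval $(\beta,\beta')$, is a child of $J$ and contains $X$. Take $\beta'$ maximal. On $(\beta,\beta')$ put $D=X-a$ if $X$ is slow, and $D=b-X$ if $X$ is fast. This distance has dimension $0$ and tends to zero as $t\downarrow\beta$. At most one trap is in force at any time, and we put $D=0$ when there is none. The function $f(x)=\int_0^x\varphi_\eta(y)\,dy$ satisfies $f(x)\ge(x-\eta)^+$ and $L_0f(x)\le2\eta+x$. Lemma \ref{lem:sum}, summed over traps, gives
\[
\bE D_t\le\eta+2\eta t+\int_s^t\bE D_v\,dv .
\]
Letting $\eta\to0$ and using Gronwall's lemma, we find that a.s.\ there are no traps.

Suppose now that $X_t\in R_t$ lies in a child $I$ of $J_t$. Then $c<X\le d$ on $[s,t]$, and we set $\rho=\min_{[s,t]}(X-c)>0$. Let $t_1$ be the infimum of the times in $[s,t]$ at which $I$ is a child of $J$. By Lemma \ref{lem:lines}\ref{l:comp}, $X$ cannot enter a child, so $X\in I$ at all these times. As $I$ is not a trap, it is alive at $t_1$. By right-continuity it is a child at $t_1$, and it contains $X_{t_1}$. Hence $t_1>s$.

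Just before $t_1$, the interval $I$ contains $X$ and has left endpoint above $c$. So it lies strictly inside $J$, but it is not a child. It therefore lies inside a child $I_2$, which must die at $t_1$. The length of $I_2$ does not vanish at $t_1$, so its left endpoint tends to $c_{t_1}$. As $I_2$ contains $X$, its length exceeds $\rho/2$ just before $t_1$. Repeat the argument with $I_2$ and such an earlier time. This produces infinitely many trajectories $I_2,I_3,\ldots$, with strictly decreasing death times, that all exceed length $\rho/2$ during $[s,t]$. That contradicts \ref{E2}.

\smallskip
\emph{Step 2: active gaps are children of $J_t$.}
Let $R'=(c',d')\in\cR_{n+1}$ be a gap in $R$. By Step 1, each child of $J_t$ is contained in $R'_t$ or disjoint from it. While $R'$ is active, let $\cC_t(R')$ be the set of children that it contains. Their left masses are at least $c'-c>0$. By continuity, a member leaves $\cC(R')$ only when its length vanishes or when $R'$ ceases to be active.

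Moreover, a trajectory $I$ can join $\cC(R')$ only at time $0$ or at its own birth. Indeed, suppose that it joined at a time $t_1>0$ in its life. Then $R'$ is alive and active around $t_1$. Just before $t_1$, the interval $I$ meets $R'$ and has left endpoint above $c$, so it lies in a member of $\cC(R')$. That member cannot die at $t_1$, so it is $I$ itself.

We may therefore apply Lemma \ref{lem:sum} to both sums in
\[
V^\eta_t=\sum_{R'\in\cR_{n+1}\text{ active}}\Big(f_\eta(|R'_t|)-\sum_{I\in\cC_t(R')}f_\eta(|I|)\Big).
\]
All intervals involved have dimension $-1$. Each bracket is nonnegative by convexity, so the jumps of $V^\eta$ are downward. In both constructions $V_0^\eta=0$. By \eqref{eq:feta}, $0\le L_{-1}f_\eta(x)\le6x$, and $L_{-1}f_\eta(x)\to2x-2x^2$ as $\eta\to0$. Define $V$ like $V^\eta$, with $x^2$ in place of $f_\eta(x)$. Dominated convergence gives
\[
\bE V_t\le2\,\bE\int_0^t\bigg[\sum_{R'\text{ active}}\Big(|R'_v|-\sum_{I\in\cC_v(R')}|I|\Big)-V_v\bigg]dv .
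\]
The sum over $R'$ vanishes for a.e.\ $v$, because $N'_v$ is full. Hence $V_t=0$ a.s. So at each dyadic time, every active $R'$ is a single child of $J$.

From such a time on, $R'$ and this child have the same endpoints by pathwise uniqueness, and the child dies exactly when $R'$ ceases to be active. Letting the dyadic time decrease to the start of the life of $R'$ shows that the active part of $R'$ is a trajectory of $N'$, of depth $\kappa+1$. This gives $(*)$ for $R'$ while it is active. While $R'$ is dissolved, $(*)$ holds with the same $J_t$ as for $R$, by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Proposition \ref{prop:exist} gives a solution $N$. Let $N'$ be another one starting from $N_0$. By Proposition \ref{prop:contain}, every trajectory of $N$ is a trajectory of $N'$ with the same depth. Conversely, let $I$ be a trajectory of $N'$. By Proposition \ref{prop:exist}, at some time $t$ in its life, $I_t$ meets a member of $N_t$ of the same depth. Members of $N'_t$ of equal depth are disjoint or equal, so $I$ is a trajectory of $N$.
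\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sync}]
The same argument, applied to the blank construction and to the trajectories that live beyond time $S$, shows that every solution equals $N^\circ$ from time $S$ on. The interval $(0,Z)$ has dimension $-2$. The increasing function
\[
g(x)=\int_0^x\frac{y}{\sqrt{1-y}}\int_y^1\frac{dz}{2z^2\sqrt{1-z}}\,dy
\]
is smooth on $(0,1]$, has bounded derivative, and solves $L_{-2}g=-1$ with $g(0)=0$. So $g(x)$ is the mean time to hit zero from $x$. Exchanging the integrals and substituting $w=\sqrt{1-z}$ gives
\[
\bE S=g(1)=\frac23\int_0^1\frac{2+w}{(1+w)^2}\,dw=\frac{1+2\log2}{3}.
\]
Since $g$ is bounded, the Markov property of $Z$ gives an exponential tail.
\end{proof}

\section{Stationarity and connection to the Aldous diffusion}

\subsection{Sample shapes}\label{sec:shapes}

For $\tau\in\bT_m$ with $m\ge2$, let $\tau\setminus i$ be the tree obtained by deleting leaf $i$ and relabeling in increasing order. Put
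\begin{equation}\label{eq:A}
\cA\Phi^\tau=\sum_{i=1}^m\Phi^{\tau\setminus i}-m(2m-3)\Phi^\tau ,
\end{equation}
and put $\cA\Phi^\tau=0$ for $m=1$. This is the rooted form of the operator of \cite{LMW}. The next identity is of a kind well known for down-up chains \cite{Fulman,FRL}.

\begin{lemma}\label{lem:chain}
For $n\ge m\ge2$, the generator of the Aldous chain on $\bT_n$ maps $\Phi^\tau$ to $\cA\Phi^\tau$.
\end{lemma}

\begin{proof}
Let $C^\tau=n(n-1)\cdots(n-m+1)\Phi^\tau$ count the injections of $[m]$ into the leaves that have shape $\tau$. We sum $C^\tau$ over the outcomes of all moves. Injections that avoid the moved leaf contribute $(n-m)(2n-3)C^\tau$. For those that give it label $i$, fix an injection of the other labels with shape $\tau\setminus i$, and let $q$ be the number of leaves that complete it to $\tau$. After one of the $n-m+1$ unused leaves is detached, there are $2q+1$ edges at which grafting gives $\tau$, or $2q-1$ if the detached leaf is one of the $q$. This makes $n-m+1+2(n-m)q$ moves, and the numbers $q$ sum to $C^\tau$. Subtracting $n(2n-3)C^\tau$ from the total leaves $(n-m+1)\sum_iC^{\tau\setminus i}-m(2m-3)C^\tau$.
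\end{proof}

We cannot apply It\^o's formula term by term to $\Phi^\tau(N_t)$, as the drifts of the small subtrees are not summable. As in Petrov's work on partitions \cite{Petrov}, we use instead monomials in which each subtree has exponent at least two.

Fix $\sigma\in\bT_j$ with $j\ge2$. An \emph{embedding} of $\sigma$ in a nest $N$ assigns to each branch point of $\sigma$ a branch point of $N$, and to its two subtrees the two sides, so that the branch points in each subtree are sent into the corresponding side. It divides $(0,1)$, up to finitely many points, into one component for each edge $e$ of $\sigma$. Let $w_e$ be the mass of this component. For a leaf edge the component is a side. For any other edge it is a side, or $(0,1)$, with both sides of one branch point removed. In a solution these components have dimensions $\delta_e=-1$ and $\delta_e=1$ respectively, by Lemma \ref{lem:persist}.

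Let $\mathbf n=(n_e)$ be integers with $n_e\ge1$ on leaf edges and $n_e\ge0$ on the others. Split $[m]$, where $m=\sum_en_e$, into groups of sizes $n_e$. Let $E(\mathbf n)\subset\bT_m$ consist of the trees obtained from $\sigma$ by replacing each leaf edge by any tree on its group, and by grafting the group of each other edge onto that edge, in any number of subtrees. Then
\begin{equation}\label{eq:Psi}
\Psi_{\mathbf n}(N):=\sum_{\text{embeddings}}\ \prod_ew_e^{n_e}=\sum_{\tau\in E(\mathbf n)}\Phi^\tau(N),
\end{equation}
provided that $N$ is full or that $n_e\ge2$ on all leaf edges. Indeed, the events that each group falls into its component are disjoint for distinct embeddings, and each gives a shape in $E(\mathbf n)$. Conversely, a branch point of the sample shape comes from a branch point of $N$ unless its right subtree is a single point of a gasket, which either proviso excludes. Disjointness alone shows that, for every nest,
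\begin{equation}\label{eq:dom}
\sum_{\text{embeddings}}\ \prod_{e\text{ leaf edge}}w_e\le1 .
\end{equation}

\begin{proposition}\label{prop:mart}
For every solution $N$ and every $\tau$, the process
\[
M^\tau_t=\Phi^\tau(N_t)-\int_0^t\cA\Phi^\tau(N_s)\,ds
\]
is a continuous martingale.
\end{proposition}

\begin{proof}
Let $n_e\ge2$ on all leaf edges, and write $w^{\mathbf n}=\prod_ew_e^{n_e}$. By \eqref{eq:WF},
\[
\cG w^{\mathbf n}=\sum_en_e(2n_e-2+\delta_e)\,w^{\mathbf n-\mathbf 1_e}-m(2m-3)\,w^{\mathbf n}.
\]
Let $\chi_\varepsilon=\prod_{e\text{ leaf edge}}\psi(w_e/\varepsilon)$, where $\psi$ is smooth and nondecreasing, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. By Lemma \ref{lem:persist}, an embedding persists while its branch points live. By \ref{E3}, the mass of one of its leaf edges tends to zero when it appears and when it disappears. By \ref{E2}, only finitely many embeddings have $\chi_\varepsilon>0$ during a bounded time interval. So Lemma \ref{lem:sum} applies to $\sum\chi_\varepsilon w^{\mathbf n}$, and there are no jump terms.

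By \eqref{eq:dom}, this sum is within $2\varepsilon$ of $\Psi_{\mathbf n}$. Also, $\cG(\chi_\varepsilon w^{\mathbf n})$ tends to $\cG w^{\mathbf n}$ as $\varepsilon\to0$, and is bounded in absolute value by $C\prod_{e\text{ leaf edge}}w_e$ uniformly in $\varepsilon$. By \eqref{eq:dom} and dominated convergence,
\[
\Psi_{\mathbf n}(N_t)-\int_0^t\Big(\sum_en_e(2n_e-2+\delta_e)\Psi_{\mathbf n-\mathbf 1_e}-m(2m-3)\Psi_{\mathbf n}\Big)(N_s)\,ds
\]
is a continuous martingale. Deleting a given label in the group of $e$ maps $E(\mathbf n)$ onto $E(\mathbf n-\mathbf 1_e)$. Each tree has $2(n_e-1)+\delta_e$ preimages, one for each edge in the part that replaces $e$. Since $N_s$ is full for a.e.\ $s$, \eqref{eq:Psi} shows that the martingale above is $\sum_{\tau\in E(\mathbf n)}M^\tau$.

Now fix $m\ge2$ and use downward induction on the number $j$ of cherries of $\tau\in\bT_m$, that is, of pairs of sibling leaves. If $j\ge2$, let $\sigma$ be spanned by one leaf from each cherry. Every other leaf of $\tau$ is attached directly to an edge of $\sigma$. This defines groups with $\tau\in E(\mathbf n)$ and with $n_e\ge2$ on leaf edges. Each tree in $E(\mathbf n)$ either has more than $j$ cherries or is a relabeling of $\tau$. Relabeling does not change $M^\tau$, so $M^\tau$ is a continuous martingale. If $j=1$, we argue in the same way with the constant $\sum_{\tau'\in\bT_m}M^{\tau'}=1$.
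\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
The relations \eqref{eq:A} for shapes with at most $m$ leaves form a finite linear system. By Lemma \ref{lem:chain} and Proposition \ref{prop:mart}, the conditional expectation of $\Phi^\tau$ at time $s+t$, given the past up to $s$, is the same linear function of $\Phi$ at time $s$ for the chain and for $N$. Next, let $\tau\in\bT_m$ and $\tau'\in\bT_{m'}$. The product $\Phi^\tau\Phi^{\tau'}$ equals the sum of $\Phi^{\tau''}$ over the trees $\tau''\in\bT_{m+m'}$ whose first $m$ leaves span $\tau$ and whose last $m'$ leaves span $\tau'$. This is exact for nests, and holds up to a uniform error $O(1/n)$ on $\bT_n$. By induction on the number of times, all mixed moments converge. The coordinates are bounded, so the finite-dimensional distributions converge.
\end{proof}

Every limit of finite trees is represented by a nest. To see this, give the leaves of $T^n\in\bT_n$ intervals of length $1/n$, placing the larger subtree on the left at each branch point. The right sides and $(0,1)$ form a nest in which $\ell\ge r$ and in which members of depth $k$ have length at most $2^{-k}$. Along a diagonal subsequence the members of non-vanishing length converge, and these two bounds show that their limits form a nest $N_0$. The description of shapes by triples gives $\Phi(T^n)\to\Phi(N_0)$ along this subsequence.

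\subsection{The stationary solution}

We use the following result of \cite{FPRW23}, stated in our units of length and time. Give the stationary Aldous chain on $\bT_n$ edges of length $(2n)^{-1/2}$ and the uniform measure on its leaves. Then its finite-dimensional distributions converge, in the rooted GHP topology, to those of the Aldous diffusion, which is path-continuous and has Brownian CRT marginals.

\begin{lemma}\label{lem:metric}
Let $\cT$ be a Brownian CRT. Almost surely, $\Phi(T^n)\to\Phi(\cT)$ for every sequence of finite trees whose rescalings converge to $\cT$ in the GHP topology. There is a measurable map $\Xi$ such that $\cT=\Xi(\Phi(\cT))$ a.s.
\end{lemma}

\begin{proof}
By \cite{AldousCRT3}, the subtree spanned by the root and $m$ sampled leaves has a uniform shape in $\bT_m$. Given the shape, its $2m-1$ edge lengths have density proportional to $se^{-s^2/2}$, where $s$ is their sum. All these lengths are positive, so the shape is a locally constant function of the distances between the sampled points and the root. GHP convergence implies convergence in law of these distances, which proves the first claim.

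The total length is $(1+o(1))\sqrt{2m}$ in probability, and it is divided among the edges as uniform spacings. So the distances between the root and the first $j$ leaves are the limits in probability, as $m\to\infty$, of their graph distances in the shape divided by $\sqrt{2m}$. Their conditional law given $\cT$ is therefore a function of $\Phi(\cT)$. These laws, for all $j$, determine $\cT$ by Gromov's reconstruction theorem (see \cite{GPW}), since the mass measure has full support.
\end{proof}

\begin{proposition}\label{prop:stationary}
All claims of Theorem \ref{thm:main} hold with the two equalities in \eqref{eq:filtrations} replaced by the inclusions $\subset$.
\end{proposition}

\begin{proof}
Let $S_s$ be the time at which the line of index $2$ from $(s,1)$ hits zero. Then $S_s-s$ has the law of $S$, so $S_{-j}\to-\infty$ a.s.\ by the Borel--Cantelli lemma. Let $N^{(j)}$ be the solution started at time $-j$ from the nest $\{(0,1)\}$. By Theorem \ref{thm:sync}, every $N^{(j')}$ with $j'\ge j$, and every two-sided solution, agrees with $N^{(j)}$ from time $S_{-j}$ on. So $N^{(j)}$ is eventually constant in $j$ on each half-line $[s,\infty)$, and its limit $N^*$ is the unique two-sided solution. It is adapted to the increments of $B$. By uniqueness it commutes with time shifts, and hence it is stationary. On $\{S_s\le t\}$, the nest $N^*_t$ is given by the blank construction started at time $s$.

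By stationarity and Proposition \ref{prop:mart}, $\bE\,\cA\Phi^\tau(N^*_0)=0$. Induction on $m$ gives $\bE\,\Phi^\tau(N_0^*)=1/|\bT_m|$ for $\tau\in\bT_m$. A uniform tree $T_0^n\in\bT_n$ has the same expectations for $n\ge m$. By the product formula in the proof of Theorem \ref{thm:chain}, $\Phi(T^n_0)\to\Phi(N_0^*)$ in distribution. Theorem \ref{thm:chain}, Lemma \ref{lem:metric} and the result quoted from \cite{FPRW23} now show that $\Phi(N^*)$ has the same finite-dimensional distributions as the image of the Aldous diffusion under $\Phi$. Hence $\Xi(\Phi(N^*_t))$, $t\in\bR$, has the finite-dimensional distributions of the Aldous diffusion. We let $\cT$ be its continuous modification.
\end{proof}

\subsection{Recovering the noise}

It remains to reconstruct the order, and then the noise, from the unordered trees. We will follow each branch point back to its birth and see which side started from zero mass. The two masses of a branch point do not suffice for this, because they lose track of the sides whenever $\ell=r$. Part \ref{s:inside} of the next lemma deals with this point.

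\begin{lemma}\label{lem:sides}
Almost surely, $N^*$ has the following properties.
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item\label{s:distinct} At no time do two branch points have the same unordered pair of masses $\{\ell,r\}$.
\item\label{s:birth} Each branch point has a finite birth time, at which $\ell$ has a positive limit.
\item\label{s:inside} At all times, each side of each branch point contains another branch point.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Pal's representation \cite[Theorem 4]{Pal13}; see also \cite[Section 4.3]{FPRW18}. Let $\sum_i\delta_i=-1$, and run the diffusion \eqref{eq:WF} on the simplex until a coordinate of negative dimension vanishes. It has the law of a vector of independent squared Bessel processes $Q_i$ of dimensions $\delta_i$, divided by their sum $Q_+$ and time-changed by the inverse of $\int dt/Q_+$. We apply this from each dyadic time.

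(i) If one branch point lies in a side of the other, their pairs differ. Otherwise their four sides are disjoint, and together with the remainder they have dimensions $(-1,-1,-1,-1,3)$. Equal pairs would require $(Q_1,Q_2)$ to equal $(Q_3,Q_4)$ or $(Q_4,Q_3)$ while all four are positive. Away from zero, the processes $\sqrt{Q_i}$ are independent Brownian motions up to a locally equivalent change of measure. Planar Brownian motion does not visit the origin at positive times, so this does not happen.

(ii) Let $P_t$ be the set of points $(\ell\wedge r,\ell\vee r)$ over the branch points of $N^*_t$. It is determined by $\Phi(N_t^*)$, since \eqref{eq:Psi} with $\sigma\in\bT_2$ gives the moments of the finite measure that has an atom of weight $w_1^2w_2^2$ at $(w_1,w_2)$ for each embedding. Each branch point traces a graph in $\bR\times\{(x,y)\colon0<x\le y\}$. By (i), \ref{E2} and \ref{E3}, these graphs are disjoint, closed and connected, and they form a locally finite family. Hence
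\begin{equation}\label{eq:graphs}
\text{the graphs are the connected components of the closure of }\bigcup_{t\text{ rational}}\{t\}\times P_t .
\end{equation}
Two independent squared Bessel processes of dimension $-1$ hit zero at finite and distinct times. Using dimensions $(-1,-1,1)$, we see that every graph ends at a finite time, at which its larger coordinate has a positive limit. The process $\Phi(N^*)$ is reversible, being a limit of reversible chains. By \eqref{eq:graphs}, the same property holds at the start of every graph. Since $r\to0$ at birth, (ii) follows.

(iii) A caterpillar is a tree with exactly one cherry. Let $j=\lceil\sqrt m\rceil$, and let $F_m(N)$ be the probability that the sample shape of size $m$ has a subtree that is a caterpillar with $j$ leaves. If a side contains no other branch point, the sample points in it form such a subtree of linear size, so $F_m(N)\to1$. On the other hand, counting such subtrees in a uniform tree gives
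\[
\bE F_m(N_0^*)\le\binom mj\,\frac{j!}{2}\,\frac{(2m-2j-1)!!}{(2m-3)!!}\le m^22^{1-j}.
\]
By \eqref{eq:A} and stationarity, $\bE(\cA F_m(N^*_0))^+\le m(2m-3)\,\bE F_m(N_0^*)$. Optional stopping in Proposition \ref{prop:mart} yields
\[
\bP\Big(\sup_{|t|\le T}F_m(N^*_t)\ge\tfrac12\Big)\le2(1+4Tm^2)\,m^22^{1-j}\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:stationary}, it remains to prove the inclusions $\supset$ in \eqref{eq:filtrations}.

\emph{From the trees to the nest.} The trees $\cT_s$, $s\le t$, determine $\Phi(N_s^*)$ at rational times $s\le t$. As in \eqref{eq:graphs}, they determine the graphs of all branch points up to time $t$, and we use these graphs as names for the branch points. By the moments \eqref{eq:Psi} with $\sigma\in\bT_3$, they also determine the mass vectors of all embeddings of a tree with three leaves. Such an embedding consists of a branch point $I$ and a branch point $I'$ in one of its sides. By Lemma \ref{lem:sides}\ref{s:distinct}, its mass vector identifies $I$ and $I'$. It also gives the mass $h_{I,I'}(s)$ of the side of $I$ that contains $I'$.

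By Lemma \ref{lem:persist}, the continuous function $h_{I,I'}$ equals $\ell(I)$ throughout the common life of $I$ and $I'$, or equals $r(I)$ throughout. By Lemma \ref{lem:sides}\ref{s:inside}, these common lives form an open cover of the life of $I$. The functions $\ell(I)$ and $r(I)$ agree on no interval, as their difference has strictly increasing quadratic variation. So on each overlap we can tell whether two functions $h_{I,I'}$ refer to the same side. Passing along overlaps, we recover the unordered pair of \emph{functions} $\{\ell(I),r(I)\}$ from the birth of $I$ up to time $t$. By Lemma \ref{lem:sides}\ref{s:birth}, $r(I)$ is the one that tends to zero at birth.

We now know, for all branch points $I$ and $I'$ alive at time $t$, whether $I'$ lies in the right side of $I$, that is, whether $I'\subset I$. The endpoints of $I'=(a,b)$ are
\[
a=\sum_{I\supseteq I',\ I\ne(0,1)}\ell(I),\qquad b=a+r(I').
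\]
Thus $N_t^*$ is determined by $(\cT_s,\,s\le t)$.

\emph{From the nest to the noise.} Fix $x\in[0,1]$, $s<t$ and $\varepsilon>0$. Enumerate the trajectories alive at dyadic times $s_i$. Let $a^i$ and $k^i$ be the left endpoint and the depth of the $i$th one on $(s_i,\zeta_i]$, extended to $\zeta_i$ by left limits. Let $A_i$ be the set of times in $(s_i,\zeta_i]$ at which $|a^i-x|<\varepsilon$ and which belong to no earlier $A_{i'}$. These sets are predictable for the filtration of $N^*$. They cover a.e.\ time, because left endpoints are dense in a full nest. By \eqref{eq:main},
\[
\frac12\sum_i\int_s^t\cf_{A_i}(v)\,\big(da^i_v-(a^i_v-k^i_v)\,dv\big)=\sum_i\int_s^t\cf_{A_i}(v)\,B(dv,a^i_v).
\]
The left side is determined by $(N_v^*,\,v\le t)$. The right side is within $\sqrt{\varepsilon(t-s)}$ of $\int_s^tB(dv,x)$ in $L^2$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\end{document}
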